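\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fo}{\mathfrak o}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\MH}{\overline M_k^{\,\mathrm{Hilb}}}
\newcommand{\MC}{\overline M_k^{\,\mathrm{Chow}}}
\newcommand{\MK}{\overline M^{\,\mathrm{KSBA}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
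\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\title[From GIT to KSBA]{From the GIT to the KSBA compactification for surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $k$ the $k$-canonical GIT compactification of the moduli of surfaces of general type maps, after normalization, onto the compactification by stable surfaces. The morphism can have positive dimensional fibres. The proof shows that at a single level $k$, which works for all degenerations at once, the large components of a Chow semistable limit are birational to the components of the stable limit.
\end{abstract}

\maketitle

\section{Introduction and summary of main result}

The moduli space of surfaces of general type has been compactified in two ways. Gieseker \cite{Gie} constructed it as a GIT quotient of $k$-canonically embedded surfaces, which gives a projective compactification for each large $k$. Koll\'ar, Shepherd-Barron and Alexeev \cite{KSB,Ko1,Al} used the minimal model program to compactify it by stable surfaces. By Odaka \cite{Od1,Od2}, this KSBA compactification is also the one selected by $K$-stability.

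For curves the two methods give the same space \cite{Mum,Gie2}. J.~Li and X.~Wang \cite{LW} proved that this remains true for weighted pointed curves, although the boundary objects then differ. They posed the problem of comparing the two compactifications in higher dimension.

For surfaces, the main result so far is negative. Answering a question of Koll\'ar, Wang and Xu \cite{WX} showed that a limit which is Chow semistable for infinitely many powers of its polarization must be the stable limit. They also gave families whose stable limit violates Mumford's bound on multiplicities. Thus the GIT limits of a family need not stabilize. Their argument lets the exponent go to infinity on a fixed limit, and does not describe the GIT limit at a given level. To our knowledge, no general relation between the two compactifications beyond birationality was known.

In this paper we show that for every large $k$ the GIT compactification dominates the KSBA compactification. The situation is thus parallel to that of vector bundles on a surface, where Gieseker's compactification maps onto Uhlenbeck's \cite{Li}.

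\smallskip
To state the results, we work over $\CC$ and fix integers $v>0$ and $\chi$. A \emph{canonical surface} is a normal projective surface $X$ with at worst Du Val singularities such that $K_X$ is ample, $K_X^2=v$ and $\chi(\cO_X)=\chi$. For $k\ge 5$ the system $|kK_X|$ embeds $X$ in $\PP^{N-1}$ with degree $d$, where
\[
d=k^2v,\qquad N=\chi+k(k-1)v/2 .
\]

\begin{defi}
Let $\Hilb_k$ (resp.\ $\Chow_k$) be the normalization of the closure of the locus of these embedded surfaces in the Hilbert scheme (resp.\ the Chow variety). We put
\[
\MH=\Hilb_k/\!\!/SL(N),\qquad \MC=\Chow_k/\!\!/SL(N),
\]
using $m$-th Hilbert points with $m\gg k$ for the first quotient. We let $\MK$ be the normalization of the closure of the locus of canonical surfaces in the coarse moduli space of stable surfaces.
\end{defi}

Gieseker's theorem says that for $k$ large in terms of $(v,\chi)$, all canonical surfaces are Hilbert stable. So $\MH$ is the normalization of his compactification.

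\begin{theo}\label{main}
There is a $k_0=k_0(v,\chi)$ such that for every $k\ge k_0$ the identity map on canonical surfaces extends to birational morphisms
\[
\MH\longrightarrow\MC\longrightarrow\MK .
\]
\end{theo}

In contrast with the case of curves, the second arrow cannot be reversed in general.

\begin{theo}\label{example}
For $(v,\chi)=(16,10)$ and all large $k$, the morphism $\MC\to\MK$ has a fibre of positive dimension.
\end{theo}

Theorem \ref{main} comes from a description of GIT limits. Let $\KK=\bigcup_l\CC(\!(t^{1/l})\!)$, and let $X$ be a canonical surface over $\KK$. It has a unique \emph{stable model} $\cX$, for which $K_\cX$ is ample and the special fibre $X_0$ is semi-log canonical \cite{KSB,Ko3}. Let $X_i$, $i\ge1$, be the components of the normalization of $X_0$, and let $D_i\subset X_i$ be the conductor. We put
\[
L_i=K_{X_i}+D_i,\qquad v_i=L_i^2,\qquad\text{so that }\textstyle\sum v_i=v .
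\]
A \emph{Chow semistable limit of $X$ at level $k$} is a Chow semistable cycle in $\PP^{N-1}_\CC$ to which some $k$-canonical embedding of $X$ specializes.

\begin{theo}\label{limit}
For every $\eps>0$ there is a $k_1=k_1(v,\chi,\eps)$ with the following property. Let $X$ be any canonical surface over $\KK$, and take a Chow semistable limit of $X$ at a level $k\ge k_1$. Then the birational map between the two models of $X$ sends the $X_i$ birationally onto distinct components $\bar Z_i$ of this cycle. Each $\bar Z_i$ has multiplicity one and satisfies
\[
|\deg\bar Z_i-v_ik^2|\le\eps k^2 ,
\]
and the rest of the cycle has degree at most $\eps k^2$.
\end{theo}

It is essential that $k_1$ does not depend on $X$. The nodes of $X_0$ may be smoothed at very different rates, so we need estimates that make no reference to these rates.

Here is the idea of the proof. A Chow semistable limit is given by a lattice in $H^0(kK_X)$ that minimizes a height. We shrink this lattice by forcing its sections to vanish to higher and higher order along $X_i$. Let $M$ be the moving part of the linear system that the lattice cuts on $X_i$. We show that the height can be made to drop at a rate of about
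\begin{equation}\label{rate}
\tfrac12\bigl(L_i\cdot M-M^2/k\bigr).
\end{equation}
By the Hodge index theorem this is positive when $0<M^2<v_ik^2$. So a minimizer must have $M^2$ at least about $v_ik^2$.

The difficulty is to obtain $L_i$ rather than $K_{X_i}$ in \eqref{rate}. On a curve, each node on the boundary of a subcurve adds $1/2$ to the Chow weight, and this gives the basic inequality of \cite{Mum,Gie2,Cap,LW}. On a surface, a double curve of degree $w$ may add only $w/3$. We show that when it adds noticeably less than $w/2$, the component behind it has small degree and can be absorbed into the subsurface being tested. Either this recovers the loss, or the component is ruled. In the ruled case a pluricanonical form has a pole on a second horizontal curve, and we continue from there. The amount to be recovered decreases geometrically along the way.

The estimates are special to surfaces, and the question in dimension three or more remains open. We do not make $k_0$ explicit.

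Section 2 sets up heights and weights. Section 3 carries out the absorption, and Section 4 proves the estimate \eqref{rate}. Theorems \ref{limit}, \ref{main} and \ref{example} are proved in Sections 5, 6 and 7.

\smallskip
\noindent{\bf List of notations}
\smallskip

\begin{tabular}{lll}
$c$; $h(\Lam)$ & $d/2N$; the height of a lattice & \eqref{height}\\
$Y$; $H$ & special fibre given by $\Lam$; its polarization & after Lem.\,\ref{min}\\
$\ell_Z(U)$; $\ell(U)$ & load of $U\subset\bar\Lam$ on $Z$; on $Y$ & Def.\,\ref{load}\\
$b(E)$ & pole order of a pluricanonical form & before Lem.\,\ref{pole}\\
$U_T$ & sections vanishing on $T\subset Y$ & \S3\\
$W$; $M$; $U_0$ & system on $X_i$; moving part; kernel & \S4\\
$\Psi_\eta(\Lam)$ & best rate of descent & before Cor.\,\ref{descent}
\end{tabular}

\section{Chow height, Chow weight and pluricanonical forms}

Until the end of Section 5, $X$ is a canonical surface over $\KK$ and $V=H^0(X,kK_X)$. We write $\val$ for the valuation of $\KK$ and $\fo$ for its ring of integers. Any finite amount of data is defined over some $R=\CC[\![t^{1/l}]\!]$, which we enlarge without comment.

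A \emph{lattice} is a free $\fo$-submodule $\Lam\subset V$ of rank $N$. We put $\bar\Lam=\Lam\otimes_\fo\CC$. A basis of $\Lam$ embeds $X$ in $\PP^{N-1}_\KK$, and the specialization of the image is the \emph{limit cycle} of $\Lam$.

The Chow form $\Ch$ of $X$ is a polynomial of degree $3d$ on $V^3$. Let $\val\Ch(\Lam)$ be the least valuation of its coefficients in a basis of $\Lam$. Dividing by the corresponding power of $t$ and reducing gives the Chow form of the limit cycle. We have
\begin{equation}\label{mono}
\val\Ch(t^a\Lam)=\val\Ch(\Lam)+3da,\qquad \val\Ch(\Lam')\ge\val\Ch(\Lam)\ \text{ if }\Lam'\subset\Lam .
\end{equation}
Fixing a volume form on $V$, we define the \emph{height}
\begin{equation}\label{height}
h(\Lam)=c\,\val\det\Lam-\tfrac16\val\Ch(\Lam),\qquad c=\frac{d}{2N}=1+\frac1k+O(k^{-2}).
\end{equation}
This is the local form of the height in \cite{CH,Wa,WX}. Part (2) of the next lemma is the minimizing property used in \cite{WX}.

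Any two lattices have bases of the form $(s_j)$ and $(t^{a_j}s_j)$. The lattices with bases $(t^{\tau a_j}s_j)$, $\tau\in[0,1]\cap\QQ$, form a \emph{segment} joining them.

\begin{lemm}\label{min}
{\rm(1)} The height is convex on segments.

{\rm(2)} If the limit cycle of $\Lam$ is Chow semistable, then $\Lam$ minimizes $h$.

{\rm(3)} Suppose $h$ is bounded below, and let $\eta>0$ be rational. Then $h+\eta\val\det$ attains a minimum on the sublattices of any given lattice.
\end{lemm}

\begin{proof}
On a segment $\val\det$ is affine and $\val\Ch$ is a minimum of affine functions. This gives (1).

For (2), take an $SL(N)$-invariant form $P$, of degree $q$ say, that does not vanish on the limit cycle. Its value at $\Ch$, written in a basis of $\Lam$, has valuation $q\val\Ch(\Lam)$. In a basis of $g\Lam$ this value is multiplied by $(\det g)^{6cq}$, and has valuation at least $q\val\Ch(g\Lam)$. Hence $h(g\Lam)\ge h(\Lam)$.

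For (3), the sublattices are given by matrices $g$ over $\fo$. As $h$ is bounded below, we may impose an upper bound on $\val\det g$. These matrices form an affinoid, on which the coefficients $P_j(g)$ of the transformed Chow form have no common zero. Consider the rational subdomain where a given $P_j$ has the least valuation. There a positive multiple of our function is, up to a constant, the valuation of a unit $(\det g)^{a}P_j^{-a'}$. It attains its minimum at a $\KK$-point by the maximum modulus principle \cite[6.2.1]{BGR}.
\end{proof}

Given $\Lam$, let $\cY$ be the normalization of the closure of $X$ in $\PP^{N-1}_R$. After enlarging $R$, its special fibre $Y$ is reduced. The pull back $H$ of $\cO(1)$ is ample on $Y$ and is generated by $\bar\Lam$. The push forward of $Y$ is the limit cycle.

We compute on a component $Z$ of $Y$ by passing to a resolution $S\to Z$, chosen so high that the moving parts of the linear systems at hand are base point free. A \emph{curve over $Z$} is an irreducible curve $E$ on such an $S$. It is \emph{contracted} if $H\cdot E=0$.

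\begin{defi}\label{load}
Let $U\subset\bar\Lam$ be a subspace and $Z$ a component of $Y$. If $U|_Z\neq0$, let $M$ be its moving part on $S$. Taking intersection numbers on $S$, we define the \emph{load}
\[
\ell_Z(U)=\begin{cases}(2H^2-H\cdot M-M^2)/6,& U|_Z\ne0,\\ H^2/2,&U|_Z=0,\end{cases}
\qquad \ell(U)=\sum_Z\ell_Z(U).
\]
\end{defi}

Clearly $0\le\ell_Z(U)\le H^2/2$.

\begin{prop}[Mumford]\label{weight}
Let $s_1,\dots,s_N$ be a basis of $\Lam$ such that $s_1,\dots,s_u$ reduce to a basis of $U$. Let $\Lam_\tau$ be spanned by $s_1,\dots,s_u,t^\tau s_{u+1},\dots,t^\tau s_N$. Then for $\tau\ge0$
\[
\val\Ch(\Lam_\tau)\le\val\Ch(\Lam)+6\tau\,\ell(U),
\]
with equality for small $\tau$.
\end{prop}

\begin{proof}
The left side is concave and piecewise linear in $\tau$. Its initial slope is the least weight of a monomial in the Chow form of the limit cycle, for the weights $(0,\dots,0,1,\dots,1)$. This is additive over the components. By \cite[Thm.\,2.9 and its proof]{Mum}, the term of $Z$ is the multiplicity with respect to $H$ of the ideal $(I_U,t)$ on $S\times\mathbb A^1$, where $I_U$ is the base ideal. It equals $3H^2$ if $I_U=0$. If $I_U=\cO(-F)$, blowing up $F\times0$ gives $3H\cdot F-F^2=2H^2-H\cdot M-M^2$.
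\end{proof}

In particular, if $\Lam$ minimizes $h$ then
\begin{equation}\label{basic}
\ell(U)\le c\,\codim U\qquad\text{for all }U\subset\bar\Lam .
\end{equation}

We will detect the singular curves of $Y$ by means of a nonzero form $\omega\in H^0(X,pK_X)$, $p>0$. The model $\cY$ is smooth over $R$ at the generic point of each component $Z$. So a unique multiple $t^{-a}\omega$ restricts to a nonzero rational $p$-canonical form $\omega_Z$ on $Z$. For a curve $E$ over $Z$ we put
\[
b(E)=-\ord_E(\omega_Z)/p .
\]

\begin{lemm}\label{pole}
Let $\Gamma\subset Y$ be an irreducible curve.

{\rm(1)} If $Y$ is generically smooth along $\Gamma$, then $b(\Gamma)\le0$.

{\rm(2)} If $Y$ is generically the transversal union of two smooth components along $\Gamma$, then the two curves $E,E'$ over $\Gamma$ satisfy $b(E)+b(E')\le2$.
\end{lemm}

\begin{proof}
In case (1), $t^{-a}\omega$ has no pole in codimension one near the generic point of $\Gamma$. Hence it is regular there.

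In case (2), the completion of $\cY$ at that point is given by $xy=t^e$ for some $e>0$. Write $\omega=\phi\,\omega_0^{p}$, where $\omega_0$ generates the relative dualizing sheaf. Then $\omega_0$ has a simple pole on each branch, and $\phi$ is regular after inverting $t$. Expand $\phi=\sum_{n\in\ZZ}\phi_n(t)x^n$. The function $\tau\mapsto\min_n(\val\phi_n+n\tau)$ is concave on $[0,e]$. Its slopes at the two ends are $o$ and $-o'$, where $o$ and $o'$ are the orders along $E$ and $E'$ of the leading terms of $\phi$ on the two branches. So $o+o'\ge0$, and $b(E)+b(E')=2-(o+o')/p\le2$.
\end{proof}

\section{Absorbing components of small degree}

In this section $\Lam$ and $\omega$ are arbitrary. We fix $0<\eps<1/3$ and put $C_\eps=3\eps^{-3}$. For a union $T$ of components of $Y$, let $I_T$ be its ideal, $\deg T$ its $H$-degree, and $U_T\subset\bar\Lam$ the space of sections vanishing on it. An irreducible curve $\Gamma\subset T$ is \emph{polar for $T$} if $T$ is generically smooth along $\Gamma$ and $b(\Gamma)>0$. We will show that polar curves can be counted with a coefficient close to $1/2$.

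\begin{prop}\label{neck}
Let $Z_0$ be a component of $Y$, and let $\Gamma_1,\dots,\Gamma_m$ be distinct curves that are polar for $Z_0$. Let $0\le w_j\le H\cdot\Gamma_j$. Suppose that the sections in $\bar\Lam$ vanishing on $\Gamma_1,\dots,\Gamma_{j-1}$ restrict to a space of dimension at least $w_j$ on $\Gamma_j$. Put $\Omega=\sum w_j$. Then there is a subspace $U\subset U_{Z_0}$ with $\dim U_{Z_0}/U\le\Omega/\eps^2$ and
\[
\ell(U)-\codim U\ \ge\ \tfrac12\deg Z_0-\codim U_{Z_0}+(\tfrac12-\eps)\Omega-2mC_\eps .
\]
\end{prop}

We first collect some facts on a smooth projective surface $S$ with a big and base point free divisor $H$.

\begin{lemm}\label{cliff}
Let $0\neq U\subset H^0(S,H)$ vanish on an effective divisor $F$, and let $x=H\cdot F$. If $x>0$, then
\[
\dim U\le\max\Bigl\{\frac{H^2-x}2+1,\ \frac{H^2-K_S\cdot H}2-x\Bigr\}\le H^2-x+1 .
\]
If $x=0$, the same bounds hold for $\dim U-1$.
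\end{lemm}

\begin{proof}
Restrict $H-F$ to a general curve in $|H|$, which is smooth and irreducible. The kernel of restriction is $H^0(-F)$. Now apply Clifford's theorem in the special case, and Riemann--Roch otherwise.
\end{proof}

\begin{lemm}\label{ruled}
{\rm(1)} If $K_S\cdot H<-3\eps H^2$ and $H^2\ge\eps^{-2}$, then there is a fibration $S\to B$ whose general fibre $f$ is a smooth rational curve with $H\cdot f<1/\eps$.

For such a fibration the following hold.

{\rm(2)} If $G$ is a reduced curve with $G\cdot f\ge2$, then $(K_S+G)\cdot H\ge-2H\cdot f$.

{\rm(3)} If $M$ is base point free and $e'=M\cdot f\ge1$, then
\[
2h^0(M)\le M^2+M^2/e'+2e'+2 .
\]
\end{lemm}

\begin{proof}
(1) The class $K_S+3\eps H$ is not pseudoeffective. So its minimal model program contracts $(-1)$-curves and ends with $\PP^2$ or a $\PP^1$-bundle. On $\PP^2$ the image of $H$ would have degree less than $1/\eps$, which forces $H^2<\eps^{-2}$. On the bundle we get $3\eps H\cdot f<2$.

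(2) We may assume that $G$ is horizontal. Let $G'$ be its union with two general fibres. Then $G'$ is connected, contains a cycle and has a component dominating $B$, so $p_a(G')>g(B)$. By adjunction, $h^0(K_S+G')\ge p_a(G')-h^1(K_S)=p_a(G')-g(B)>0$. Intersect with $H$.

(3) We follow the method of Xiao \cite{Xi}. Choose fibres $f_1,f_2,\dots$, each general with respect to the previous ones. Let $M_j$ be the moving part of $|M-f_1-\dots-f_j|$ as long as this system is nonempty, and let $e_j=M_j\cdot f$. For $j<j'$, the class $M_j-M_{j'}$ is numerically $(j'-j)f$ plus an effective divisor. So $e_j$ is nonincreasing and
\begin{equation}\label{xiao}
M_j^2-M_{j'}^2\ge(j'-j)(e_j+e_{j'}).
\end{equation}
Put $\tau_i=\max\{j: e_j\ge i\}$ for $0\le i\le e'$. Restricting to the successive fibres gives
\[
h^0(M)\le\sum_j(e_j+1)=\sum_{i=0}^{e'}(\tau_i+1).
\]
Summing \eqref{xiao} along $0,\tau_{e'},\tau_{e'-1},\dots,\tau_0$ gives $M^2\ge2\sum\tau_i-(\tau_0+\tau_{e'})$. Summing along $0,\tau_{e'},\tau_0$ gives $M^2\ge e'(\tau_0+\tau_{e'})$. These three inequalities imply (3).
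\end{proof}

The next definition keeps track of the load that we still expect from components outside $T$.

\begin{defi}
A \emph{charge} on $T$ is a pair $(D,w)$. Here $D$ is a curve over a component $Z\not\subset T$, whose image is a curve in $T$, and the \emph{weight} $w$ satisfies $0\le w\le H\cdot D$. Each charge is assigned one of two types, subject to
\[
\text{\rm type I: }\ b(D)<2;\qquad\qquad\text{\rm type II: }\ 2w\le\ord_D(I_T)\,H\cdot D .
\]
A \emph{system of charges} is a finite set of charges with distinct curves such that, for each $Z\not\subset T$, the total weight $w_Z$ of the charges over $Z$ satisfies
\begin{equation}\label{system}
w_Z\le\dim\bar\Lam|_Z-\dim U_T|_Z .
\end{equation}
\end{defi}

\begin{lemm}\label{charge}
Let $\Gamma$ be polar for $T$ and let $0\le w\le H\cdot\Gamma$. Then there are charges over $\Gamma$ of total weight $w$, namely either one of type {\rm I} or at most two of type {\rm II}.
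\end{lemm}

\begin{proof}
By Lemma \ref{pole}(1), $\Gamma$ lies on a component outside $T$. Consider the curves over such components that dominate $\Gamma$. If there are two or more, we give two of them the weight $w/2$ and type II. Suppose there is only one, say $D$ over $Z$. We give it the weight $w$. It can be given type II unless $\ord_D(I_T)=1$ and $D\to\Gamma$ is birational. In that case Nakayama's lemma shows that $\cO_{Z,\Gamma}$ is a discrete valuation ring whose maximal ideal is generated by $I_T$. So $Z$ and $T$ are generically transversal along $\Gamma$, and Lemma \ref{pole}(2) gives $b(D)\le2-b(\Gamma)<2$.
\end{proof}

\begin{lemm}\label{absorb}
Let $T$ carry a system of charges. Suppose that $Z\not\subset T$ has $\nu$ charges over it, of total weight $w$, and that
\begin{equation}\label{thin}
\ell_Z(U_T)<(1-\eps)w/2-\nu C_\eps .
\end{equation}
Let $u=\dim U_T|_Z$. Then $u\le w/(2\eps)$, and there is a number $0\le w'\le(1-3\eps)w$ with
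\begin{equation}\label{gain}
\deg Z-2u\ge(1-\eps^2)w-w' .
\end{equation}
If $w'>0$, then one of the $\nu$ charges has type {\rm I}, and there is a curve $\Gamma\subset Z$, not contained in $T$ and polar for $T\cup Z$, with $w'\le\min\{H\cdot\Gamma,\ \dim U_T|_\Gamma\}$.
\end{lemm}

\begin{proof}
We work on a resolution $S$ of $Z$. By \eqref{thin}, $\nu\ge1$ and $w>6\nu\eps^{-3}$. By \eqref{system} and Lemma \ref{cliff}, $w\le H^2+2$. So \eqref{thin} also forces $U_T|_Z\ne0$. Write $H=M+F$ for its moving and fixed parts, and put
\[
x=H\cdot F,\qquad y=M\cdot F\ge0 .
\]
Then $H^2=M^2+x+y$ and $\ell_Z(U_T)=(2x+y)/6$. The divisor $F$ contains $\ord_D(I_T)D$ for each charge over $Z$, so $H^2\ge x\ge w$. The Hodge index theorem gives $y\ge x(1-x/H^2)$. Hence \eqref{thin} implies
\begin{equation}\label{sizes}
y<(1-3\eps)w,\qquad x<3w/2,\qquad 3\eps H^2<x .
\end{equation}
In particular $u\le H^2\le w/(2\eps)$.

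If $2u\le H^2-x+2$, then \eqref{gain} holds with $w'=0$. Otherwise Lemma \ref{cliff} gives $-K_S\cdot H>x>3\eps H^2$. By Lemma \ref{ruled}(1), $S$ is then ruled by curves $f$ with $e=H\cdot f<1/\eps$. Since $2e+2\le\eps^2w$, it suffices to find $w'$ as in the statement with
\begin{equation}\label{goal}
2u\le H^2-x+w'+2e+2 .
\end{equation}

\smallskip
\emph{Step 1: \eqref{goal} holds with $y$ in place of $w'$.} Let $e'=M\cdot f$. If $e'=0$, then $M$ is numerically a sum of $y/e$ fibres, so $u\le y+1$. If $e'\ge1$, the class $e'F-(e-e')M$ is orthogonal to $f$. Thus
\[
e'^2F^2-2e'(e-e')y+(e-e')^2M^2\le0 .
\]
As $F^2=x-y>0$, we get $e'<e$ and $M^2\le2e'y$, and we apply Lemma \ref{ruled}(3). In both cases $2u\le M^2+2y+2e=H^2-x+y+2e$.

\smallskip
\emph{Step 2: two horizontal curves.} Let $0\ne U'\subset U_T|_Z$ vanish on a divisor $F'\ge F$. Suppose that $G$ is a reduced curve with $G\cdot f\ge2$, each of whose components is contracted or lies in $F'$. Then $-K_S\cdot H\le H\cdot F'+2e$ by Lemma \ref{ruled}(2), and Lemma \ref{cliff} gives
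\begin{equation}\label{two}
2\dim U'\le H^2-H\cdot F'+2e .
\end{equation}
If such a $G$ exists for $F'=F$, then \eqref{goal} holds with $w'=0$. From now on we assume that it does not.

\smallskip
\emph{Step 3: a new pole.} Each vertical charge has weight at most $e$, and $\nu e<w/4$. So there is a horizontal charge $(D,w_D)$. By Step 2 it is the only one, and $D\cdot f=1$. Then $2w_D>3w/2>x$, so it has type I. The divisor of $\omega_Z$ has degree $-2p$ on $f$, that is,
\[
\sum_E b(E)\,E\cdot f=2 .
\]
Since $b(D)<2$, there is a horizontal curve $E\ne D$ with $b(E)>0$. By Step 2, $E$ is neither contracted nor contained in $F$. So its image is a curve $\Gamma\subset Z$ that is not in the base locus of $U_T$. In particular $\Gamma\not\subset T$.

Let $\sigma=\dim U_T|_\Gamma$, so that $1\le\sigma\le H\cdot\Gamma+1$. Let $\mu$ be the multiplicity of $Z$ along $\Gamma$. The subspace $U'\subset U_T|_Z$ of sections vanishing on $\Gamma$ has dimension $u-\sigma$. It vanishes on a divisor $F'\ge F+E$ with $H\cdot F'=x+\mu H\cdot\Gamma$. If $U'\ne0$, then \eqref{two} with $G=D+E$ gives
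\[
2u\le H^2-x-\mu(\sigma-1)+2\sigma+2e .
\]
If $U'=0$, then $u=\sigma$. A general curve of $|H|$ on $Z$ meets $\Gamma$ in at least $\sigma-1$ points outside the base locus, and has multiplicity at least $\mu$ at each. Some nonzero section in $U_T|_Z$ vanishes at $\sigma-1$ of them. It is nonzero on the curve because $x>0$, so $\mu(\sigma-1)\le H^2-x$. Thus in both cases
\[
2u\le H^2-x+(2-\mu)(\sigma-1)+2e+2 .
\]
If $\mu\ge2$, we take $w'=0$. If $\mu=1$, then $\Gamma$ is polar for $T\cup Z$, and by Step 1 we may take $w'=\min\{y,\sigma-1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neck}]
We start with $T=Z_0$, and apply Lemma \ref{charge} to each pair $(\Gamma_j,w_j)$. For a component $Z\neq Z_0$, the sum of the $w_j$ with $\Gamma_j\subset Z$ is at most the dimension of the restriction of $\bar\Lam$ to the union of these curves. This gives \eqref{system}.

Whenever some $Z\not\subset T$ satisfies \eqref{thin}, we replace $T$ by $T\cup Z$ and discard the charges over $Z$. If $w'>0$ in Lemma \ref{absorb}, we add the charges that Lemma \ref{charge} attaches to $(\Gamma,w')$. The remaining old charges keep their types, since $I_T$ decreases. The new curves differ from the old ones, since $\Gamma\not\subset T$. Condition \eqref{system} persists, because for $Z'\supset\Gamma$ we have
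\[
\dim U_T|_{Z'}-\dim U_{T\cup Z}|_{Z'}\ge\dim U_T|_\Gamma\ge w' .
\]
If charges of type I are counted twice, the number of charges does not increase. So there are never more than $2m$ of them. The process stops, as $Y$ has finitely many components.

Let $\Omega_T$ be the total weight of the charges on $T$. Each step lowers it by $w-w'\ge3\eps w$. Hence the numbers $w$ of all the steps add up to at most $\Omega/(3\eps)$. Each step raises $\codim U_T$ by $u\le w/(2\eps)$, which gives the bound on $\dim U_{Z_0}/U_T$. By \eqref{gain}, the quantity
\[
\deg T-2\codim U_T+\Omega_T
\]
drops by at most $\eps^2w$ in each step, and so by at most $\eps\Omega/3$ in total. At the end \eqref{thin} fails for every $Z\not\subset T$, so
\[
\ell(U_T)\ge\tfrac12\deg T+\tfrac12(1-\eps)\Omega_T-2mC_\eps .
\]
Since $\Omega_T\le\Omega$, the subspace $U=U_T$ has the required properties.
\end{proof}

\section{Main estimate for a component of the stable limit}

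From now on $C$ denotes a positive constant depending only on $(v,\chi)$, which may change from line to line. A condition that $k$ be large may involve $(v,\chi)$ and the small parameters at hand. It never involves $X$ or a lattice.

Stable surfaces with $K^2=v$ form a bounded family \cite{Al}, hence so do the log canonical pairs $(X_i,D_i)$. So there is an $r=r(v)$ such that $rL_i$ is Cartier. In particular $v_i\ge r^{-2}$. Further, each pair has a log resolution $S_0$ and a very ample divisor $A$ on $S_0$ with the following properties. The union $\Delta$ of the strict transform of $D_i$ and the exceptional curves has at most $C$ components and nodes, and $CL_i-A$ and $CL_i-\Delta$ are pseudoeffective. Here and below we omit pull backs from the notation.

We fix $i$ and write $L=L_i$. On a blow-up $S$ of $S_0$ we define $B$ by $K_S+B=L$. Its coefficients are at most one, and $B\le\Delta$.

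The stable model is smooth at the generic point of $X_i$. Thus every $s\in V$ has an order $\ord(s)$ along $X_i$ as a $k$-canonical form, normalized by $\ord(ts)=\ord(s)+1$. For a lattice $\Lam$, let $\ord\Lam$ be the least order of its elements. We define:
\begin{itemize}
\item $W=W(\Lam)$, the space of restrictions to $X_i$ of the forms $t^{-\ord\Lam}s$, $s\in\Lam$;
\item $U_0$, the kernel of the surjection $\bar\Lam\to W$;
\item $M=M_i$, the moving part of $W$ on a sufficiently high blow-up $S$ of $S_0$.
\end{itemize}
Suppose $M^2>0$. Then the centre of $X_i$ on $\cY$ is a component $Z_0$ of $Y$, and the normal models $\cX$ and $\cY$ agree at its generic point. So $S$ is a resolution of $Z_0$, we have $H=M$ on $S$, and $U_{Z_0}=U_0$.

The goal of this section is the following estimate, valid for all lattices.

\begin{theo}\label{estimate}
Let $\theta>0$ and $0<\eps<1/3$, and let $k$ be large. If $\dim W\ge\theta k^2$, then there is a subspace $U\subset U_0$ with
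\[
\dim U_0/U\le Ck/\eps^2,\qquad \ell(U)-\codim U\ge\tfrac12L\cdot M-C\eps k .
\]
\end{theo}

We need some rough bounds first.

\begin{lemm}\label{rough}
For every lattice we have $\sum_iL_i\cdot M_i\le kv$. Moreover
\[
A\cdot M\le Ck,\quad\Delta\cdot M\le Ck,\quad K_S\cdot M\ge-Ck,\quad\dim W\le M^2/2+Ck .
\]
\end{lemm}

\begin{proof}
Take a model dominating $\cX$ and $\cY$. On its special fibre $K_\cX$ and $H$ are nef, with intersection number $kv$. The strict transform of $X_i$ contributes $L_i\cdot M_i$. This proves the first inequality. The next three follow, since $M$ is nef and $B\le\Delta$. If $M^2>0$, the last one follows from Lemma \ref{cliff}. If $M^2=0$, then $W$ maps $S$ to a point or to a curve of degree at least $\dim W-1$, so $\dim W\le A\cdot M+1$.
\end{proof}

Next we show that Riemann--Roch on a general curve of the system is accurate up to a bounded error. For related uses of the bounds of Clifford and Castelnuovo in stability questions, see \cite{Gie,ZLi}. Castelnuovo's bound \cite[III.2]{ACGH} says that a curve with a birational linear series of degree $\delta$ and dimension $q\ge2$ has genus
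\begin{equation}\label{cast}
g\le\sum_{j\ge1}\max\{0,\ \delta-1-j(q-1)\}\le\frac{\delta^2}{2(q-1)} .
\end{equation}

\begin{lemm}\label{curve}
Suppose $\dim W\ge\theta k^2$ and $k$ is large. Let $\cC\subset S$ be a general member of the moving part of $W$, and let $g$ be its genus.

{\rm(1)} We have $g\ge\theta k^2/2$.

{\rm(2)} For a line bundle on $\cC$ of degree at most $Ck$, the number of sections is bounded in terms of $v,\chi,\theta$.

{\rm(3)} If $\dim W\ge(M^2-kv)/2$, then $K_S\cdot M\le Ck$.
\end{lemm}

\begin{proof}
By Lemma \ref{rough}, $M^2\ge2\theta k^2-Ck$. So $\cC$ is smooth and irreducible, and $2g-2=M^2+K_S\cdot M$ gives (1). The system $|A|$ is birational on $\cC$, hence so is its product with any effective line bundle. Applying \eqref{cast} to this product and using (1) gives (2).

For (3), apply \eqref{cast} to $(M+A)|_\cC$. Here $\delta\le M^2+Ck$ and $q\ge\dim W-2\ge M^2/2-Ck$. The term $j=1$ is at most $M^2/2+Ck$, the term $j=2$ is at most $Ck$, and the others vanish. So $K_S\cdot M=2g-2-M^2\le Ck$.
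\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
We have $M^2>0$ and $\ell(U_0)\ge M^2/2$. If $\dim W<(M^2-kv)/2$, we can take $U=U_0$, since $L\cdot M\le kv$. So by Lemma \ref{curve}(3) we may assume $K_S\cdot M\le Ck$.

Let $E\subset S$ have positive coefficient in $B$. Its log discrepancy for $(S_0,\Delta)$ is an integer less than one, hence zero. So $E$ is a component of $\Delta$ or a monomial valuation at a node of $\Delta$. Let $\mathcal E$ be the set of such $E$ with $M\cdot E>0$ and $\ord_E\Delta\le1/\eps$. It has at most $C/\eps^2$ elements. The other such curves have total $M$-degree at most $\eps\Delta\cdot M$. Therefore
\begin{equation}\label{log}
K_S\cdot M+\sum_{E\in\mathcal E}M\cdot E\ge L\cdot M-C\eps k .
\end{equation}
Choose $p$ such that $pK_\cX$ is Cartier and base point free. Choose $\omega\in H^0(\cX,pK_\cX)$ that generates it at the generic point of the centre of each $E\in\mathcal E$. Then $b(E)$ is the coefficient of $E$ in $B$, so $b(E)>0$ for $E\in\mathcal E$.

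Let $\Gamma_1,\dots,\Gamma_m\subset Z_0$ be the images of the curves in $\mathcal E$. Let $\delta_j$ be the total $M$-degree of the curves in $\mathcal E$ over $\Gamma_j$. Then $\sum\delta_j\le\Delta\cdot M\le Ck$. Let $\sigma_j$ be the dimension of the restriction to $\Gamma_j$ of the sections vanishing on $\Gamma_1,\dots,\Gamma_{j-1}$. Then $\sigma_j\le H\cdot\Gamma_j+1$.

If $Z_0$ is generically smooth along $\Gamma_j$, then $\Gamma_j$ is polar for $Z_0$, and we put
\[
\delta_j'=\delta_j=H\cdot\Gamma_j,\qquad w_j=\max\{\sigma_j-1,0\}.
\]
Otherwise we put $\delta_j'=\max\{\delta_j,2H\cdot\Gamma_j\}$ and $w_j=0$. In both cases
\begin{equation}\label{sigma}
\sigma_j-\delta_j'\le(w_j-\delta_j)/2+1 .
\end{equation}
The ideal of $\Gamma_j$ cuts out on $S$ a divisor of $M$-degree $\mult_{\Gamma_j}(Z_0)\,H\cdot\Gamma_j\ge\delta_j'$. Hence the sections vanishing on all the $\Gamma_j$ vanish on a fixed divisor $\Xi\subset\cC$ of degree $\sum\delta_j'\le Ck$. By Riemann--Roch,
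\[
\dim W\le\sum\sigma_j+1+\frac{M^2-K_S\cdot M}2-\sum\delta_j'+h^0(K_S|_\cC+\Xi).
\]
The last term is bounded by Lemma \ref{curve}(2). Put $\Omega=\sum w_j\le Ck$. By \eqref{log} and \eqref{sigma}, for $k$ large we get
\[
\tfrac12M^2-\dim W+\tfrac12\Omega\ge\tfrac12L\cdot M-C\eps k .
\]
The theorem now follows from Proposition \ref{neck}, applied to those $\Gamma_j$ that are polar.
\end{proof}

For $\eta>0$ we define
\[
\Psi_\eta(\Lam)=\max_{U\subset U_0}\bigl(\ell(U)-(c+\eta)\codim U\bigr).
\]
The maximum exists because $6\ell(U)$ is an integer between $0$ and $3d$.

\begin{coro}\label{descent}
{\rm(1)} There is a $C_1=C_1(v,\chi)$ such that $\Psi_\eta(\Lam)+\eta\dim W\ge-C_1k$ for all $\eta$ and $\Lam$.

{\rm(2)} For $0<\theta<1/2$ there are $\gamma(\theta)>0$ and $\eta(\theta)>0$ with the following property. Let $0<\eta\le\eta(\theta)$ and let $k$ be large. Then for every lattice and every number $n\ge\dim W$ with $\theta\le2n/(v_ik^2)\le1-\theta$, we have
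\[
\Psi_\eta(\Lam)+\eta n\ge\gamma(\theta)k .
\]
\end{coro}

\begin{proof}
For (1), take $U=U_0$. We have $\ell(U_0)\ge M^2/2\ge\dim W-Ck$ and $(c-1)\dim W\le(c-1)N\le Ck$.

If $\dim W\le n/2$, then (2) follows from (1), since $\eta n/2$ has order $k^2$. Otherwise write $\dim W=z^2v_ik^2/2$, where $z>0$ and $\theta/2\le z^2\le1-\theta$. By the Hodge index theorem and Lemma \ref{rough},
\[
L\cdot M\ge(v_iM^2)^{1/2}\ge zv_ik-o(k).
\]
Also $(c-1)\dim W=z^2v_ik/2+O(1)$. The subspace given by Theorem \ref{estimate} then yields
\[
\Psi_\eta(\Lam)+\eta n\ge\bigl(z(1-z)v_i/2-C\eps-C\eta/\eps^2-o(1)\bigr)k .
\]
The first term in the bracket has a positive lower bound depending only on $\theta$ and $v$. We choose first $\eps$ and then $\eta(\theta)$ small enough.
\end{proof}

\section{Chow semistable limits}

This section proves Theorem \ref{limit}. The main step is to integrate Corollary \ref{descent}.

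\begin{theo}\label{large}
Let $0<\theta\le1/100$ and let $k$ be large. If $\Lam$ minimizes the height, then for every $i$
\[
\dim W(\Lam)\ge(1-\theta)v_ik^2/2 .
\]
\end{theo}

\begin{proof}
We rescale $\Lam$ so that $\ord\Lam=0$. It has a basis $s_1,\dots,s_N$ and there are rational numbers $0=\rho_1\le\dots\le\rho_N$ with
\[
\ord\Bigl(\sum a_js_j\Bigr)=\min_j(\val a_j+\rho_j).
\]
For rational $\lam\ge0$ let $\Lam(\lam)=\{s\in\Lam:\ord(s)\ge\lam\}$. This lattice has the basis $t^{\max\{\lam-\rho_j,0\}}s_j$. Put
\[
n(\lam)=\#\{j:\rho_j\le\lam\},\qquad G(\lam)=\int_0^\lam n .
\]
Then $\dim W(\Lam(\lam))=n(\lam)$ and $\val\det\Lam(\lam)=\val\det\Lam+G(\lam)$. Let $\lam_0$ be the least $\lam$ with $n(\lam)\ge(1-\theta)v_ik^2/2$. It exists since $N=vk^2/2+O(k)$. We suppose that $\lam_0>0$ and derive a contradiction.

\smallskip
\emph{Step 1: $n(\lam)$ has order $k^2$ on most of $[0,\lam_0]$.} Let $M$ be the moving part of $W(\Lam(\lam))$. We apply Proposition \ref{weight} to $\Lam(\lam)$, with $\tau=\lam$ and with $U$ spanned by the reduction of $t^\lam s_1$. This section is nonzero on $X_i$, so $6\ell(U)\le3d-M^2$. The resulting lattice lies in $t^\lam\Lam$. By \eqref{mono},
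\[
\val\Ch(\Lam(\lam))-\val\Ch(\Lam)\ge\lam M^2 .
\]
Now $h(\Lam(\lam))\ge h(\Lam)$ and $c\le4/3$. With Lemma \ref{rough} this gives
\[
\lam\bigl(n(\lam)-C_2k\bigr)\le4G(\lam)
\]
for some $C_2=C_2(v,\chi)$. So the function $G_1(\lam)=G(\lam)+C_2k\lam/3$ satisfies $\lam G_1'\le4G_1$, where $G_1'$ is the right derivative. Thus $G_1/\lam^4$ is nonincreasing, and $G_1(\lam_0)\ge\lam_0n(\lam_0)/4$. Since $n(\lam)\ge G(\lam)/\lam$, we obtain
\begin{equation}\label{cubic}
n(\lam)\ge\tfrac14(\lam/\lam_0)^3n(\lam_0)-C_2k\qquad(0<\lam\le\lam_0).
\end{equation}

\smallskip
\emph{Step 2: the constants.} Choose $0<\alpha<1/2$ with $C_1\alpha<\gamma(\theta)/4$, and put $\theta'=\min\{\theta,\alpha^3/8\}$. Choose a rational $\eta>0$ that is at most $\eta(\theta)$ and $\eta(\theta')$. These choices depend only on $v,\chi,\theta$. By \eqref{cubic}, for $k$ large the ratio $2n(\lam)/(v_ik^2)$ lies in $[\theta,1-\theta]$ on $[\lam_0/2,\lam_0)$, and in $[\theta',1-\theta']$ on $[\alpha\lam_0,\lam_0)$. Define
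\[
\psi(\lam)=\begin{cases}-C_1k,&0\le\lam<\alpha\lam_0,\\ 0,&\alpha\lam_0\le\lam<\lam_0/2,\\ \gamma(\theta)k,&\lam_0/2\le\lam<\lam_0.\end{cases}
\]
Then $\int_0^{\lam_1}\psi>0$ for $\lam_1=3\lam_0/4$. A lattice $\Lam'\subset\Lam$ with $\ord\Lam'=\lam<\lam_0$ has $W(\Lam')\subset W(\Lam(\lam))$. So Corollary \ref{descent} gives
\begin{equation}\label{psi}
\Psi_\eta(\Lam')+\eta\,n(\lam)\ge\psi(\lam).
\end{equation}

\smallskip
\emph{Step 3: descent.} For $\Lam'\subset\Lam$ and rational $\lam\ge0$ put
\[
\Phi(\Lam')=h(\Lam')-h(\Lam)+\eta(\val\det\Lam'-\val\det\Lam),\qquad
\Theta(\lam)=\min_{\Lam'\subset\Lam(\lam)}\Phi(\Lam').
\]
The minimum is attained by Lemma \ref{min}(3). As $\Lam$ minimizes $h$, we have
\begin{equation}\label{lower}
\Theta(0)=0,\qquad\Theta(\lam)\ge\eta\,G(\lam)\ge\eta\lam .
\end{equation}
Consider a segment from a sublattice of $\Lam(\lam)$ to a sublattice of $\Lam(\lam')$. Looking at its basis, we see that the lattice with parameter $\tau$ lies in $\Lam((1-\tau)\lam+\tau\lam')$. So $\Theta$ is convex by Lemma \ref{min}(1). By \eqref{lower} it is then strictly increasing.

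Let $\lam<\lam_0$, and let $\Lam'$ attain $\Theta(\lam)$. Since $\Theta$ is strictly increasing, $\ord\Lam'=\lam$. Take a subspace $U$ attaining $\Psi_\eta(\Lam')$, and form $\Lam'_\tau$ as in Proposition \ref{weight}. The basis vectors lifting $U$ have order greater than $\lam$. Hence for small rational $\tau>0$,
\[
\Lam'_\tau\subset\Lam(\lam+\tau),\qquad\Phi(\Lam'_\tau)=\Theta(\lam)-\tau\Psi_\eta(\Lam').
\]
By \eqref{psi}, the right derivative of $\Theta$ satisfies $\Theta'(\lam)\le\eta\,n(\lam)-\psi(\lam)$.

Convexity gives $\Theta(\lam')-\Theta(\lam)\le(\lam'-\lam)\Theta'(\lam')$ for $\lam<\lam'$. Summing over finer and finer rational partitions of $[0,\lam_1]$, we get
\[
\Theta(\lam_1)\le\eta\,G(\lam_1)-\int_0^{\lam_1}\psi<\eta\,G(\lam_1).
\]
This contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
The given cycle is the limit cycle of a lattice $\Lam$, which minimizes $h$ by Lemma \ref{min}(2). Below, $o(1)$ tends to zero as $k\to\infty$, uniformly in $X$ and $\Lam$.

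Theorem \ref{large} and Lemma \ref{rough} give $M_i^2\ge(v_i-o(1))k^2$ for all $i$. We also have $(L_i\cdot M_i)^2\ge v_iM_i^2$ and $\sum L_i\cdot M_i\le k\sum v_i$. There are at most $r^2v$ indices $i$. Hence
\begin{equation}\label{close}
L_i\cdot M_i=(v_i+o(1))k,\qquad M_i^2=(v_i+o(1))k^2 .
\end{equation}
So the $X_i$ are birational to distinct components $Z_i$ of $Y$. Let $\bar Z_i\subset\PP^{N-1}$ be the image of $Z_i$, let $\bar d$ be its degree, and let $\mu$ be its multiplicity in the limit cycle. It remains to prove that $\mu=1$. For then $Z_i\to\bar Z_i$ is birational, the $\bar Z_i$ are distinct, and $\deg\bar Z_i=M_i^2$.

The space $U_0$ vanishes on every component of $Y$ over $\bar Z_i$. So \eqref{basic} gives
\[
\mu\bar d/2\le c\dim W\le\dim W+Ck .
\]
Let $\bar g$ be the geometric genus of a general hyperplane section of $\bar Z_i$. By Lemma \ref{cliff},
\[
\dim W\le2+\max\{\bar d/2,\ \bar d-\bar g\}.
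\]
Suppose $\mu\ge2$. Since $\dim W$ has order $k^2$, these two inequalities force $\mu=2$ and $\bar g\le Ck$. Then the curve $\cC$ of Lemma \ref{curve} maps with degree at most two to a curve of genus $\bar g$. If the degree is two, a general pencil in $|A|$ does not factor through this map, and the Castelnuovo--Severi inequality applies. In either case $g\le2\bar g+A\cdot M\le Ck$. This contradicts Lemma \ref{curve}(1).
\end{proof}

\section{Construction of the morphism}

We now pass from limits to moduli spaces. As in the case of curves \cite[\S6]{LW}, we prove a finiteness statement and apply Zariski's main theorem.

\begin{prop}\label{finite}
Let $k$ be large, and fix a Chow semistable cycle in $\PP^{N-1}$. The canonical surfaces over $\KK$ that have this cycle as a limit have only finitely many stable limits, up to isomorphism.
\end{prop}

\begin{proof}
By Theorem \ref{limit}, each $X_i$ comes with a birational map to a component $\bar Z$ of the cycle, and distinct $X_i$ give distinct components. We recover in turn $X_i$, $D_i$ and the gluing.

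Let $(X_j',D_j')$ be a component of the stable limit of a second surface, attached to the same $\bar Z$. On a common resolution of $X_i$, $X_j'$ and $\bar Z$, let $L$ and $L'$ be the two log canonical classes. Let $a$ be the hyperplane class divided by $k$. By \eqref{close}, the numbers $L^2$, $L'^2$, $L\cdot a$ and $L'\cdot a$ all equal $a^2+o(1)$. So the projections of $L$ and $L'$ to $a^\perp$ have square $o(1)$. The intersection form is negative definite on $a^\perp$, hence $L\cdot L'=a^2+o(1)$ too. But $L^2$, $L\cdot L'$ and $L'^2$ lie in $r^{-2}\ZZ$. So for $k$ large they are equal, and $L\equiv L'$ by the Hodge index theorem. Then the maps to $X_i$ and $X_j'$ contract the same curves, so $X_i\dashrightarrow X_j'$ is an isomorphism. Thus $\bar Z$ determines $X_i$ and the map $X_i\dashrightarrow\bar Z$.

This map contracts finitely many curves. Let $E$ be a component of $D_i$ that is not one of them. Choosing $\omega$ as in the proof of Theorem \ref{estimate}, we have $b(E)=1$. By Lemma \ref{pole}(1), $Y$ is singular along the image of $E$. Since $\bar Z$ has multiplicity one, the support of the cycle is also singular along the image of $E$. This leaves finitely many possibilities for $E$, and hence for the reduced divisor $D_i$.

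Finally, $X_0$ is determined by the pairs $(X_i,D_i)$ and an involution of the normalization of $\coprod D_i$, which preserves the different \cite[Prop.\,5.3, 5.12]{Ko2}. This normalization with its different is a log canonical curve with ample log canonical class. It therefore has finitely many automorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $m\gg k$, Hilbert semistability implies Chow semistability (see \cite{Mor}). So the Hilbert--Chow map induces a morphism $\MH\to\MC$. By Gieseker's theorem, all canonical surfaces are then Chow semistable. The Hilbert--Chow map is injective on these surfaces, so $\Hilb_k\to\Chow_k$ is birational.

Let $\mathcal G\subset\Chow_k^{ss}\times\MK$ be the closure of the graph of the rational classifying map. It is proper and birational over $\Chow_k^{ss}$. Every closed point of $\mathcal G$ is the limit of an arc whose generic point is a $k$-canonically embedded canonical surface. Its two coordinates lie over a Chow semistable limit and over the stable limit of that surface. By Proposition \ref{finite}, the projection $\mathcal G\to\Chow_k^{ss}$ has finite fibres. As $\Chow_k$ is normal, it is an isomorphism.

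The resulting morphism $\Chow_k^{ss}\to\MK$ is $SL(N)$-invariant, because it is so on a dense subset. Hence it factors through $\MC$. The morphism $\MH\to\MC$ is surjective, and the composite $\MH\to\MK$ is birational by Gieseker's theorem. So both morphisms are birational.
\end{proof}

\section{A fibre of positive dimension}

To prove Theorem \ref{example} we use a two dimensional family of stable surfaces with a single Chow unstable member.

\begin{proof}[Proof of Theorem \ref{example}]
Let $q_1,q_2$ be quadrics in $x_0,\dots,x_3$ that cut out a smooth elliptic curve. In $\PP(1,1,1,1,2)$, with last coordinate $y$, consider the flat family
\[
Q_{a,b}=\{q_1=ay,\ q_2=by\},\qquad(a,b)\in\mathbb A^2 .
\]
For $(a,b)\ne0$ this is isomorphic to the quadric $bq_1=aq_2$, which has at worst a node. The surface $Q_{0,0}$ is the cone over an elliptic normal curve of degree $8$.

Choose a form of degree $8$ whose zero locus misses the vertex and meets $Q_{0,0}$ transversally. Let $X_{a,b}$ be the double cover of $Q_{a,b}$ branched along it. Its canonical bundle is the pull back of $\cO(2)$. Let $\mathcal B$ be a small affine neighbourhood of $0\in\mathbb A^2$. Over $\mathcal B\setminus0$ the fibres are canonical surfaces with $(v,\chi)=(16,10)$. The fibre $X_{0,0}$ is stable, with two simple elliptic points of multiplicity $8$.

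For large $k$ we embed this family in $\PP^{N-1}\times\mathcal B$ by the $k$-canonical forms. Let $U$ be the space of sections on $X_{0,0}$ vanishing at one of the singular points. The computation in Proposition \ref{weight} gives $\ell(U)=8/6>c$. So $X_{0,0}$ is Chow unstable; this is Mumford's multiplicity bound \cite[\S3]{Mum}. All the other fibres are Chow semistable.

Take invariant forms $P_0,\dots,P_l$ of the same degree whose common zeros are the unstable Chow forms. They define a morphism $\MC\to\PP^l$. On $\mathcal B$ they give functions whose only common zero is $0$. The ideal they generate is not invertible, so its blow-up has a fibre $F\subset\PP^l$ of positive dimension over $0$.

Every point of $F$ is the limit along an arc of $\mathcal B$ through $0$. Lift the generic point of this arc to $\Hilb_k(\KK)$, and take the limit of its image in $\MC$. This limit maps to the given point of $F$. In $\MK$ it maps to one of the finitely many points over $[X_{0,0}]$. Hence one of these points has an infinite fibre.
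\end{proof}

\begin{thebibliography}{ACGH}
\bibitem[Al]{Al} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[Cap]{Cap} L. Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994).
\bibitem[CH]{CH} M. Cornalba, J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[Gi1]{Gie} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43 (1977).
\bibitem[Gi2]{Gie2} D. Gieseker, \emph{Lectures on moduli of curves}, Tata Institute, 1982.
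\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).
\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[Ko3]{Ko3} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KSB]{KSB} J. Koll\'ar, N. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).
\bibitem[Li]{Li} J. Li, \emph{Algebraic geometric interpretation of Donaldson's polynomial invariants}, J. Differential Geom. 37 (1993).
\bibitem[LW]{LW} J. Li, X. Wang, \emph{Hilbert--Mumford criterion for nodal curves}, Compos. Math. 151 (2015).
\bibitem[ZLi]{ZLi} Z. Li, \emph{Chow stability of polarized K3 surfaces with ADE singularities}, arXiv:2611.17901.
\bibitem[Mor]{Mor} I. Morrison, \emph{GIT constructions of moduli spaces of stable curves and maps}, Surveys in Differential Geometry 14 (2009).
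\bibitem[Mum]{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).
\bibitem[Od1]{Od1} Y. Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).
\bibitem[Od2]{Od2} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. 177 (2013).
\bibitem[Wa]{Wa} X. Wang, \emph{Height and GIT weight}, Math. Res. Lett. 19 (2012).
\bibitem[WX]{WX} X. Wang, C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).
\bibitem[Xi]{Xi} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).
\end{thebibliography}

\end{document}
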